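# Almost all prime-order twists of a curve of genus at least two have only trivial rational points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let C be a curve of genus at least 2 over a number field, with an automorphism of prime order. We prove unconditionally that on 100% of the corresponding twists of C, every rational point is a fixed point of the automorphism. In particular, 100% of the quadratic twists of any hyperelliptic curve have no rational points other than Weierstrass points. We give applications to the Hasse principle, to quadratic points on curves, and to parametric Galois extensions.

## 1. Introduction

Let $k$ be a number field, $C/k$ a smooth projective geometrically connected curve of genus $g\ge2$, and $\tau$ a $k$-automorphism of $C$ of prime order $\ell$. Each $\chi\in\operatorname{Hom}(G_k,\mathbb Z/\ell)$ defines a twist $C^\chi$. The fixed points of $\tau$ lie on every twist, and we call them *trivial*. Put
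$$\operatorname{Sp}(C)=\{\chi: C^\chi\text{ has a nontrivial }k\text{-point}\}.$$
The basic example is the family $dy^2=f(x)$.

Let $\Omega$ be the set of geometric fixed points of $\tau$. Let $\alpha$ be the proportion of elements of $\operatorname{Gal}(k(\Omega)/k)$ that fix a point of $\Omega$, and put $\kappa=(\ell-1)\alpha$.

We order characters by the norm of the conductor $\mathfrak f(\chi)$. By [Wr], the number with $N\mathfrak f(\chi)\le X$ is $\asymp X(\log X)^{\kappa_0-1}$, where $\kappa_0=(\ell-1)/[k(\mu_\ell):k]$. At a fixed point, $\tau$ acts on the tangent line by a primitive $\ell$-th root of unity. The field of definition of that point therefore contains $\mu_\ell$, so $\kappa\le\kappa_0$.

### Previous results

Granville [Gr] conjectured that very few quadratic twists of a hyperelliptic curve over $\mathbb Q$ have nontrivial points. Assuming abc, he proved the bound $X^{1/(g-1)+o(1)}$, which gives density zero when $g\ge3$.

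König and Legrand [KL, Questions 1.1 and 1.6] asked whether the specializations of a Galois cover of $\mathbb P^1_{\mathbb Q}$ have density zero, and whether this holds even among the extensions with no local obstruction. They expect density zero whenever $g\ge2$. For abelian covers with sufficiently many branch points, they proved both statements under abc. Also under abc, Clark and Watson [CW] showed that a hyperelliptic curve over $\mathbb Q$ of genus at least 3 with no rational Weierstrass point has many twists violating the Hasse principle.

Two kinds of unconditional density results were known.

* **Local obstructions.** These apply when some Galois element acts on $\Omega$ without fixed points. See Legrand [Le], König–Legrand [KL], Khawaja–Siksek [KS] and, for covers of elliptic curves, Mocanu–Ţurcaş [MT]. The resulting bound is $X(\log X)^{\kappa-1}$. It saves nothing if there is a rational fixed point, and it cannot detect failures of the Hasse principle.
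* **Selmer ranks and Chabauty's method.** For certain odd-degree hyperelliptic curves over $\mathbb Q$, Smith [Sm, Example 3.7] showed that 100% of the twists in some congruence classes have one rational point. In the other classes he obtained at most three points for 100% of twists.

### New results

**Theorem 1.** *For every $(k,C,\tau)$ as above there is $\delta>0$ such that*
$$\#\{\chi\in\operatorname{Sp}(C):N\mathfrak f(\chi)\le X\}\ll X(\log X)^{\kappa-1-\delta}.$$
*In particular, $\operatorname{Sp}(C)$ has density zero.*

For example, let $f\in\mathbb Q[x]$ be any separable polynomial of degree at least 5. Then only $O(X/(\log X)^\delta)$ squarefree integers $|d|\le X$ admit a rational solution of $dy^2=f(x)$ with $y\ne0$.

**Corollary 2.** *Suppose $C/\langle\tau\rangle\cong\mathbb P^1_k$. Among the twists that have points over every completion of $k$, 100% have no nontrivial $k$-point. If $\tau$ has no $k$-rational fixed point, 100% of them violate the Hasse principle.*

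This answers both questions of König and Legrand for groups of prime order, in every genus $g\ge2$ and over every number field. It also removes abc from the result of Clark and Watson and extends it to genus 2.

**Corollary 3.** *Let $C/k$ be any smooth projective geometrically connected curve of genus at least 3, or one of genus 2 whose Jacobian does not have Zariski dense $k$-points. Then $C(L)=C(k)$ for 100% of quadratic extensions $L/k$, ordered by discriminant.*

For these curves, this is the quadratic case of the conjecture of Khawaja and Siksek [KS, Conjecture 3]. Applied to $X_1(16)$, it shows that 0% of quadratic fields carry an elliptic curve with a point of order 16.

**Corollary 4.** *Let $\ell\ge5$. There is a $\mathbb Z/\ell$-extension of $k(t)$ specializing to every $\mathbb Z/\ell$-extension of $k$ if and only if $\zeta_\ell+\zeta_\ell^{-1}\in k$.*

We do not obtain the power saving that Granville predicts, nor the remaining genus 2 case of Corollary 3.

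### Method

The starting point is an idea of Xu and Sun [XS, Theorems 5.1 and 10.4], developed for cyclotomic elements of $K_2$. They use tame symbols to show that a value of a binary form is an $\ell$-th power apart from prescribed primes, with a residue congruence at each of those primes. They use Faltings' theorem to exclude the case in which no such prime is left.

We apply this dichotomy to the primes at which a twist ramifies. Suppose the quotient is $\mathbb P^1$ and $r=|\Omega|$. At a split prime, a point can meet any of the $r$ branch points, and each choice imposes $r-2$ power residue conditions. The inequality $r\ell^{2-r}<1$ holds exactly when $g\ge2$. We show that either these conditions are sufficiently independent, or the point lifts to one of finitely many auxiliary curves.

The descent map is the classical one (see [BS]). Our treatment of "linked" variables follows Heath-Brown [HB] and Fouvry–Klüners [FK]. Section 4 uses Kummer theory in the style of Bashmakov and Ribet.

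## 2. Preliminaries

Let $Y=C/\langle\tau\rangle$, and identify $\Omega$ with the branch locus in $Y$. The fibre over $P\in Y(k)\setminus\Omega$ is a $\mathbb Z/\ell$-torsor, with class $\chi_P$. Then $\operatorname{Sp}(C)$ is the set of all $\chi_P$. If $Y$ has genus at least 2, this set is finite by Faltings' theorem [F1]. So we assume that $Y$ is $\mathbb P^1$ or an elliptic curve. In particular $\Omega\neq\emptyset$.

Fix a finite Galois extension $K/k$ containing $k(\Omega)$, and hence $\mu_\ell$. Let $G$ be its Galois group. By Kummer theory $K(C)=K(Y)(f^{1/\ell})$ for some $f\in K(Y)$. After a suitable identification $\mathbb Z/\ell\cong\mu_\ell$, the restriction $\chi_P|_{G_K}$ is the Kummer class of $f(P)$. Here we discard the finitely many zeros and poles of $f$.

Let $\mathcal P$ be the set of primes of $k$, unramified in $K$, whose Frobenius fixes a point of $\Omega$. It has density $\alpha$. Outside a finite set $S_0$ of places, $\chi_P$ can ramify at $p$ only if $P$ meets $\Omega$ modulo $p$, and then $p\in\mathcal P$.

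A finite set $S\supseteq S_0$ of places of $k$ is *suitable* for a finite extension $L\supseteq K$ if:

* it contains the infinite places, the places above $\ell$, and those ramified in $L$;
* the ring $\mathcal O_{L,S}$ is principal.

Given $S$, let $\mathfrak n(\chi)$ be the product of the primes outside $S$ at which $\chi$ ramifies. By class field theory,
$$\#\{\chi:\mathfrak n(\chi)=\mathfrak n\}\ll_S(\ell-1)^{\omega(\mathfrak n)},\tag{1}$$
where $\omega$ counts prime factors.

A subset of $\operatorname{Sp}(C)$ is *negligible* if it satisfies the bound of Theorem 1 for some $\delta>0$. A set of primes has *density at most $\eta$* if its sum of $1/Np$ over $Np\le x$ is at most $\eta\log\log x+O(1)$. We use Chebotarev's theorem in this form.

Given $\varepsilon>0$, put $y=\exp((\log X)^\varepsilon)$. A prime of $k$ is *small* if $Np\le y$, and *large* otherwise. A quantity is *tiny* if it is $O(Xy^{-c})$ for some $c>0$. A tiny quantity remains tiny when multiplied by a fixed power of $\log X$.

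We use two standard estimates.

**(A)** [Te, Theorem III.3.5]. Let $w$ be multiplicative on squarefree ideals of $k$, with $0\le w(p)\le B$. Then for $x\ge1$,
$$\sum_{N\mathfrak n\le x}w(\mathfrak n)\ll_{k,B}\frac{x}{\log 2x}\exp\Big(\sum_{Np\le x}\frac{w(p)}{Np}\Big).$$

**(B)** [La]. For each number field $L$ there is $\lambda>0$ such that every nonprincipal ray class character $\psi$ with finite modulus $\mathfrak f$ satisfies $\sum_{N\mathfrak a\le x}\psi(\mathfrak a)\ll_L N\mathfrak f\cdot x^{1-\lambda}$.

By partial summation, (B) gives $L(s,\psi)\ll\log(3N\mathfrak f)$ for $1<s\le2$. Taking $s=1+1/\log X$ yields
$$\operatorname{Re}\sum_{N\mathfrak Q\le X}\frac{\psi(\mathfrak Q)}{N\mathfrak Q}\le\log\log(3N\mathfrak f)+O_L(1).\tag{2}$$
Here and below, $\mathfrak Q$ denotes a prime ideal.

If $\mu_\ell\subset L$ and $\beta\in L^\times$, let $\psi_\beta$ be the primitive character attached to the $\ell$-th power residue symbol $(\beta/\cdot)$. At $\mathfrak Q\nmid\ell$, its conductor exponent is 1 if $\ell\nmid v_{\mathfrak Q}(\beta)$, and 0 otherwise. Moreover, $\psi_\beta(\mathfrak Q)=1$ exactly when $\beta$ is an $\ell$-th power in $L_{\mathfrak Q}$.

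The next lemma is a standard type of bilinear estimate.

**Lemma 5.** *Fix a number field $L$ and $B\ge1$. There is $c\in(0,\frac12]$ with the following property. Let $U,V\ge2$, and let $\mathcal C$ be a set of at most $BV$ primitive ray class characters of $L$, with conductors of norm at most $BV^B$. If $|a_{\mathfrak Q}|,|b_\psi|\le1$, then*
$$\Sigma:=\sum_{\psi\in\mathcal C}\sum_{N\mathfrak Q\le U}a_{\mathfrak Q}b_\psi\,\psi(\mathfrak Q)\ll UV\min(U,V)^{-c}\log V.$$

*Proof.* Put $H=(1+2B)/\lambda$. Let $t\ge1$ be the least integer with $U^t\ge V^H$, so $t\ll\log V$. Hölder's inequality gives
$$|\Sigma|^t\le(BV)^{t-1}\Big|\sum_{N\mathfrak a\le U^t}a'_{\mathfrak a}\sum_\psi b'_\psi\psi(\mathfrak a)\Big|$$
for some coefficients with $|a'_{\mathfrak a}|\le t!$ and $|b'_\psi|\le1$. Applying (B) to $\psi\overline{\psi'}$ for $\psi\ne\psi'$, we get
$$\sum_{N\mathfrak a\le U^t}\Big|\sum_\psi b'_\psi\psi(\mathfrak a)\Big|^2\ll VU^t+V^{2+2B}U^{t(1-\lambda)}\ll VU^t.$$
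By Cauchy's inequality, $\Sigma\ll tUV^{1-1/(2t)}$. If $t=1$ this suffices. If $t\ge2$, then $U^{t-1}<V^H$, so $V^{1/(2t)}\ge U^{1/(4H)}$. ∎

## 3. A sieve lemma

The following lemma exploits a prime whose exponent is not divisible by $\ell$.

**Lemma 6.** *Let $L\supseteq K$ satisfy $[L:k]\le d$, and let $S$ be suitable for $L$. Put $\eta=\eta(d)=1/(64d\ell^{d+1})$ and fix $0<\varepsilon\le\eta$. Let $\mathcal T$ be a set of primes of $k$ of density at most $\eta$, and $\mathcal E$ a set of primes of $L$ of density at most $1/4$.*

*Consider the $\chi\in\operatorname{Sp}(C)$ with $N\mathfrak f(\chi)\le X$ for which some $\beta\in L^\times$ satisfies both of the following.*

1. *The set of $\mathfrak Q$ outside $S$ with $\ell\nmid v_{\mathfrak Q}(\beta)$ is nonempty. Each such $\mathfrak Q$ lies over a prime factor of $\mathfrak n(\chi)$ that is small or belongs to $\mathcal T$.*
2. *$\beta$ is an $\ell$-th power in $L_{\mathfrak Q}$ whenever $\mathfrak Q\notin\mathcal E$ lies over a large prime factor $q\notin\mathcal T$ of $\mathfrak n(\chi)$.*

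*The number of these $\chi$ is $\ll X(\log X)^{\kappa-1-1/(16d)}$.*

*Proof.* We regard $\beta$ modulo $\ell$-th powers and call the set in condition 1 its *support*. The number of classes with support above a given squarefree ideal $\mathfrak a$ is $\ll\ell^{d\omega(\mathfrak a)}$. Call $\beta$ *good* if
$$\operatorname{Re}\sum_{N\mathfrak Q\le X}\frac{\psi_\beta(\mathfrak Q)}{N\mathfrak Q}\le3\varepsilon\log\log X.$$

**Step 1: we may assume that $\beta$ is good.** Let $\mathfrak s$ be the product of the small primes dividing $\mathfrak n=\mathfrak n(\chi)$, and put $y_1=\exp((\log X)^{2\varepsilon})$. By (1), the number of $\chi$ with $N\mathfrak s>y_1$ is
$$\ll\sum_{N\mathfrak n\le X}\ell^{\omega(\mathfrak n)}\frac X{N\mathfrak n}\Big(\frac{N\mathfrak s}{y_1}\Big)^{1/\log y}\ll Xy^{-1}(\log X)^{O(1)},$$
which is tiny. If $N\mathfrak s\le y_1$ and the support of $\beta$ lies above $\mathfrak s$, then (2) shows that $\beta$ is good for large $X$.

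Suppose instead that the support contains a prime above a large $p\mid\mathfrak n$. Write $\mathfrak n=p\mathfrak n'$ and $\beta=\beta_p\beta'$. Here $\beta'$ has support above $\mathfrak n'$, and $\beta_p$ is a nontrivial product of fixed generators of the primes of $\mathcal O_{L,S}$ above $p$, with exponents in $[0,\ell-1]$.

Fix $\mathfrak n'$ and $\beta'$, and put $Z=X/N\mathfrak n'\ge y$. There are $O(Z)$ possibilities for $\beta_p$, and their characters are distinct. If $\beta$ is not good and $X$ is large, then
$$\Big|\sum_{y<N\mathfrak Q\le X}\frac{\psi_{\beta_p}(\mathfrak Q)\psi_{\beta'}(\mathfrak Q)}{N\mathfrak Q}\Big|\ge1.$$
By Lemma 5 on dyadic ranges of $N\mathfrak Q$, the sum of the left side over $\beta_p$ is $\ll Zy^{-c}(\log X)^2$. Summing over $\mathfrak n'$ and $\beta'$ with the weight (1) gives a tiny total.

**Step 2: good $\beta$.** Since $1-\operatorname{Re}\psi_\beta\le2$, the primes with $N\mathfrak Q\le X$ and $\psi_\beta(\mathfrak Q)\ne1$ satisfy
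$$\sum\frac1{N\mathfrak Q}\ge\frac{1-3\varepsilon}2\log\log X-O(1).$$
Discard those in $\mathcal E$ and those of residue degree greater than 1 over $k$. Let $\mathcal F_\beta$ be the set of large primes $q\notin\mathcal T$ below the remaining ones. These split in $K$, so $\mathcal F_\beta\subset\mathcal P$. Uniformly in $\beta$,
$$\sum_{q\in\mathcal F_\beta}\frac1{Nq}\ge\Big(\frac{1-6\varepsilon}{4d}-\eta-\varepsilon\Big)\log\log X-O(1)\ge\frac{\log\log X}{8d}-O(1).$$

Write $\mathfrak n=\mathfrak a\mathfrak b$, where $\mathfrak a$ collects the primes that are small or in $\mathcal T$. By condition 1, $\beta$ has support above $\mathfrak a$. By condition 2, all primes of $\mathfrak b$ lie in $\mathcal P\setminus\mathcal F_\beta$. Applying (1) and (A) to the sum over $\mathfrak b$ bounds the count by
$$\ll X(\log X)^{\kappa-1/(8d)}\sum_{N\mathfrak a\le X}\frac{\ell^{(d+1)\omega(\mathfrak a)}}{N\mathfrak a\,\log(2X/N\mathfrak a)}.$$
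By (A) on dyadic ranges, the last sum is $\ll(\log X)^{-1+2\eta\ell^{d+1}}\log\log X$. Since $2\eta\ell^{d+1}=1/(32d)$, the lemma follows. ∎

## 4. Values of functions on elliptic curves

**Proposition 7.** *Let $F\supseteq K$ be a number field, $E/F$ an elliptic curve, and $h\in F(E)^\times$ a function whose divisor is not divisible by $\ell$. Then the set of $\chi\in\operatorname{Sp}(C)$ such that $\chi|_{G_F}$ is the Kummer class of $h(P)$, for some $P\in E(F)$, is negligible.*

Taking $E=Y$ and $h=f$ proves Theorem 1 when $Y$ has genus 1.

*Proof.* Enlarge $F$ so that the zeros and poles of $h$ lie in $\Gamma=E(F)$. Let $B\neq\emptyset$ be the set of points at which the order of $h$ is prime to $\ell$.

For $S$ large and $\mathfrak P$ a prime of $F$ outside $S$, the curve $E$ has good reduction, the zeros and poles of $h$ remain distinct, and
$$v_{\mathfrak P}(h(P))=\sum_b\operatorname{ord}_b(h)\,(P\cdot b)_{\mathfrak P}.\tag{3}$$
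Here $(P\cdot b)_{\mathfrak P}$ is the intersection multiplicity. The prime of $k$ below $\mathfrak P$ divides $\mathfrak n(\chi)$ exactly when (3) is prime to $\ell$. In that case $P$ reduces to a point of $B$.

We use Serre's theorem on homotheties [Wi, Théorème 3]. For an abelian variety over a number field, there is $c\ge1$ such that, for all coprime integers $a$ and $M$, some Galois element acts on the $M$-torsion as $a^c$. This has two consequences.

**(a)** Let $n$ be a sufficiently large prime, $M$ a multiple of $n$, and $R\in\Gamma\setminus n\Gamma$. A central element of $\operatorname{Gal}(F(E[M])/F)$ acts on $E[n]$ as a scalar other than 1. Hence $H^1(\operatorname{Gal}(F(E[M])/F),E[n])=0$, and so $R\notin nE(F(E[M]))$.

If $L\supseteq F(E[n])$ is a number field with $R\notin nE(L)$, then $L(\frac1nR)/L$ is Galois of degree at least $n$. So the primes $\mathfrak Q$ of $L$ at which $R$ reduces into $nE(\mathbb F_{\mathfrak Q})$ have density at most $1/n$.

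**(b)** For a prime $m$, let $\mathcal T_m$ be the set of primes of $k$ lying below a good prime $\mathfrak P$ with $m\mid\#E(\mathbb F_{\mathfrak P})$. Then $\mathcal T_m$ has density $O(1/m)$.

Indeed, let $\mathcal A=\operatorname{Res}_{F/k}E$. With finitely many exceptions, Frobenius at a prime of $\mathcal T_m$ has eigenvalue 1 on $\mathcal A[m]$. The Galois image contains a group of scalars of order $\gg m$. Each coset of this group has at most $2\dim\mathcal A$ elements with eigenvalue 1.

**Choice of two primes.** Choose a prime $n\ne\ell$ with $n\ge4|B|$, large enough for (a), such that no non-torsion difference of points of $B$ lies in $n\Gamma$. Put $d=\ell^{|B|}[F(E[n]):k]$. Next choose a prime $m>n$ such that $m\equiv1\pmod\ell$, $m\nmid\#\Gamma_{\rm tors}$, and $\mathcal T_m$ has density at most $\eta(d)$. By the Mordell–Weil theorem, it suffices to treat $P$ in a single coset $P_0+mn\Gamma$.

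**The coset does not meet $B$.** For each $b\in B$, the point $P_0-b$ lies outside $n\Gamma$ or outside $m\Gamma$. By (a), outside a set of primes of $F(E[mn])$ of density at most $1/4$, no point of the coset reduces to a point of $B$. So a fixed subset of $\mathcal P$ of positive density contains no divisor of $\mathfrak n(\chi)$. By (1) and (A), these $\chi$ form a negligible set.

**The coset meets $B$.** After a translation, we may assume that $O\in B$ and $P\in mn\Gamma$. Write $P=mR$ with $R\in\Gamma$. Let
$$\Psi_m=mx^{(m^2-1)/2}+\cdots$$
be the $m$-th division polynomial, with divisor $[m]^*(O)-m^2(O)$. Put $\beta=\Psi_m(R)$.

For each torsion point $b\in B$, let $b'\in\Gamma_{\rm tors}$ be the unique point with $mb'=b$. Put $c_O=m$, and $c_b=\Psi_m(b')\in F^\times$ for $b\ne O$. Let $L$ be obtained from $F(E[n])$ by adjoining $\ell$-th roots of all the $c_b$, so that $[L:k]\le d$. Enlarge $S$ so that it is suitable for $L$, the $c_b$ are $S$-units, and the Weierstrass model is smooth outside $S$.

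Let $\mathcal E$ be the set of primes of $L$ at which some non-torsion $b\in B$ reduces into $nE(\mathbb F_{\mathfrak Q})$. Since $[L:F(E[n])]$ is prime to $n$, no such $b$ lies in $nE(L)$. By (a), $\mathcal E$ has density at most $1/4$. We check the conditions of Lemma 6 with $\mathcal T=\mathcal T_m$.

*Condition 1.* Outside $S$ we have
$$v_{\mathfrak P}(\beta)=(P\cdot O)_{\mathfrak P}-m^2(R\cdot O)_{\mathfrak P}.$$
If $R$ reduces to $O$, the two multiplicities agree, so $\ell\mid v_{\mathfrak P}(\beta)$. Thus if $\ell\nmid v_{\mathfrak P}(\beta)$, then $R$ reduces to a point of order $m$, and $\ell\nmid(P\cdot O)_{\mathfrak P}$. The prime below $\mathfrak P$ then lies in $\mathcal T_m$, and it divides $\mathfrak n(\chi)$ by (3).

If the support of $\beta$ is empty, then $R$ lifts to an $L$-point on one of finitely many curves $uw^\ell=\Psi_m(R)$, with $u$ an $S$-unit. These are geometrically irreducible ramified covers of $E$, so they have genus at least 2. By Faltings' theorem, this happens for only finitely many $P$.

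*Condition 2.* Let $\mathfrak Q\notin\mathcal E$ lie over a prime $q\mid\mathfrak n(\chi)$ with $q\notin\mathcal T_m$, and put $\mathfrak P=\mathfrak Q\cap F$. Then $P\equiv b\pmod{\mathfrak P}$ for some $b\in B$. Since $P\in n\Gamma$ and $\mathfrak Q\notin\mathcal E$, the point $b$ is torsion. Multiplication by $m$ is injective on $E(\mathbb F_{\mathfrak P})$, so $R\equiv b'\pmod{\mathfrak P}$.

If $b\ne O$, then $\beta/c_b$ is a principal unit at $\mathfrak P$. If $b=O$, then $\beta/(mz^{1-m^2})$ is a principal unit, where $z$ is the formal group parameter of $R$. In both cases $\beta$ is an $\ell$-th power in $L_{\mathfrak Q}$.

Lemma 6 completes the proof. ∎

## 5. Covers of the projective line

Now let $Y=\mathbb P^1$, with a coordinate $t$ such that $\infty\notin\Omega$. Put $r=|\Omega|$, and let $\theta_j\in K$ be the coordinate of $j\in\Omega$. In this section the letter $g$ denotes elements of $G$. We may take
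$$f=c_0\prod_{j\in\Omega}(t-\theta_j)^{a_j},\qquad 0<a_j<\ell,\qquad\sum_j a_j\equiv0\pmod\ell.$$
The genus of $C$ is $(\ell-1)(r-2)/2\ge2$. Hence:

* if $\ell=2$, then $r$ is even and $r\ge6$;
* if $\ell=3$, then $r\ge4$;
* if $\ell\ge5$, then $r\ge3$.

Let $\zeta_j$ be the eigenvalue of $\tau$ on the tangent line at the point above $j$. It lies in $k_j:=k(\theta_j)$. We have $g\zeta_j=\zeta_{gj}$, and $\zeta_j^{a_j}$ is independent of $j$.

Suppose $\sigma\in G$ fixes $i\in\Omega$. Then $\sigma$ fixes $\mu_\ell$, so $a_j$ is constant on $\sigma$-orbits. Since $\sum a_j\equiv0$, some $\sigma$-orbit other than $\{i\}$ has size prime to $\ell$. Let $s(\sigma)$ be the number of $\sigma$-orbits on $\Omega$. It follows that the group
$$\mathcal H(\sigma,i)=\Big\{T:\Omega\to\mathbb F_\ell\ :\ T\circ\sigma=T,\ \ T(i)=0,\ \ \sum_jT(j)=0\Big\}$$
has order $\ell^{s(\sigma)-2}$.

### 5.1. Factorization and residue conditions

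Let
$$A=\{(x_j)\in K^\Omega: x_{gj}=gx_j\text{ for all }g\in G,\ j\in\Omega\}.$$
This is a product of fields $k_j$, one for each $G$-orbit. For $x\in A^\times$ and $T\in\mathcal H(\sigma,i)$, put $x^T=\prod_jx_j^{T(j)}$, with exponents taken in $[0,\ell-1]$. Put also $\Delta_{i,T}=\prod_{j\ne i}(\theta_i-\theta_j)^{T(j)}$. Both elements lie in the fixed field $K^\sigma$.

Let $L=K((\theta_i-\theta_j)^{1/\ell}:i\ne j)$. Choose $S$ suitable for $L$ and so large that:

* $\mathcal O_{k,S}$ and all the $\mathcal O_{k_j,S}$ are principal;
* the $\theta_j$ are $S$-integers;
* $c_0$ and the differences $\theta_i-\theta_j$ are $S$-units.

For each prime $p\notin S$, fix a prime $\mathfrak P$ of $K$ above it, with Frobenius $\sigma_p$. If $p\in\mathcal P$, write $(\cdot/\mathfrak P)$ for the $\ell$-th power residue symbol of $K^{\sigma_p}$ at the prime below $\mathfrak P$. That prime has norm $Np$.

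For $j\in\Omega$, fix a generator $\pi_{p,j}$ of the prime $\{x:x_j\in\mathfrak P\}$ of $\mathcal O_{A,S}$. Choose it with components 1 outside the orbit $Gj$. Then
$$v_{g\mathfrak P}\big((\pi_{p,j})_{j'}\big)=\begin{cases}1&\text{if }g^{-1}j'\in\langle\sigma_p\rangle j,\\0&\text{otherwise.}\end{cases}\tag{4}$$

Let $P=[x:z]\notin\Omega\cup\{\infty\}$, with $x,z\in\mathcal O_{k,S}$ coprime. Put $D=(x-\theta_jz)_j\in A^\times$ and $\mathfrak n=\mathfrak n(\chi_P)$.

A prime $\mathfrak P$ outside $S$ divides at most one component $D_i$. If it does, then $\sigma_pi=i$ and $z$ is a unit at $p$. Modulo $\ell$-th powers, $f(P)=c_0\prod D_j^{a_j}$. Therefore $p\mid\mathfrak n$ exactly when some $i_p\in\Omega$ satisfies $v_{\mathfrak P}(D_{i_p})\equiv e_p\pmod\ell$ with $1\le e_p\le\ell-1$. This gives the factorization
$$D=D_\flat\,w^\ell,\qquad D_\flat=u\prod_{p\mid\mathfrak n}\pi_{p,i_p}^{e_p}.\tag{5}$$
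Here $w\in A^\times$, and $u$ lies in a fixed finite set of $S$-units of $A$.

Call data $(u,\mathfrak n,(i_p,e_p)_{p\mid\mathfrak n})$ with $\sigma_pi_p=i_p$ a *pattern*. The pattern of $P$ determines $\chi_P|_{G_K}$. So it determines $\chi_P$ up to boundedly many choices.

For any pattern and any $p\mid\mathfrak n$, define a character of $\mathcal H(\sigma_p,i_p)$ by
$$\Theta_p(T)=\Big(\frac{D_\flat^T\,\Delta_{i_p,T}^{-1}}{\mathfrak P}\Big).$$
The numerator is a unit at $\mathfrak P$, by (4) and because $T(i_p)=0$. If the pattern comes from a point, then $D_j\equiv z(\theta_{i_p}-\theta_j)\pmod{\mathfrak P}$. Since $\sum T(j)=0$, we obtain the residue conditions
$$\Theta_p=1\quad\text{for all }p\mid\mathfrak n.\tag{6}$$

Fix a sufficiently small $\varepsilon>0$. Given a pattern with $N\mathfrak n\le X$, let $I$ be the union of the orbits $Gi_p$ over the **large** primes $p\mid\mathfrak n$. Put $J=\Omega\setminus I$. There are finitely many choices of $u$ and $I$, so we fix them. We distinguish three cases.

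### 5.2. First case: $|I|\ge3$ or $|J|\le1$

The number of patterns satisfying (6) at all large primes is
$$\sum_{\text{patterns}}\ \prod_{\substack{p\mid\mathfrak n\\ p\text{ large}}}\Big(\ell^{2-s(\sigma_p)}\sum_{T_p\in\mathcal H(\sigma_p,i_p)}\Theta_p(T_p)\Big).\tag{7}$$
Expand the product. In each term, define the *type* of a large prime $p$ to consist of $(\sigma_p,i_p,e_p,T_p)$, together with the classes of all the $\pi_{p,j}$ modulo $\ell$-th powers in $\prod_{v\in S}(A\otimes_kk_v)^\times$. There are finitely many types.

Let $p\ne p'$ be large primes of types $\mathbf t=(\sigma,i,e,T,\dots)$ and $\mathbf t'=(\sigma',i',e',T',\dots)$. The only factor of the term that involves both primes is
$$M(p,p')=\Big(\frac{\pi_{p,i}^{T'}}{\mathfrak P'}\Big)^{e}\Big(\frac{\pi_{p',i'}^{T}}{\mathfrak P}\Big)^{e'}.$$

**Lemma 8.** *Fix $\mathbf t$ and $\mathbf t'$. Then $M(p,p')=\xi\cdot(\gamma_{p'}/\mathfrak P)$, where the root of unity $\xi$ depends only on the types, and $\gamma_{p'}\in K^\sigma$ is independent of $p$. The element $\gamma_{p'}$ is a unit outside $S$ and $p'$. For all $g\in G$,*
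$$v_{g\mathfrak P'}(\gamma_{p'})\equiv e'\,T(gi')+e\,\nu_g(i,\mathbf t')\pmod\ell,\tag{8}$$
*where $\nu_g(i,\mathbf t')$ depends only on $g$, $i$ and $\mathbf t'$.*

*Proof.* The second factor of $M(p,p')$ already has the required form. By (4), it contributes $e'T(gi')$ to (8).

For the first factor, write $\pi=\pi_{p,i}$. Let $O$ be a $\sigma'$-orbit and choose $j\in O$. Modulo $\mathfrak P'$, the product $\prod_{j'\in O}\pi_{j'}$ is the residue field norm of $\pi_j$. Its symbol at $\mathfrak P'$ is therefore the power residue symbol of $\pi_j$ at $\mathfrak P'\cap k_j$, computed in $k_j$. This equals 1 unless $j\in Gi$.

If $j\in Gi$, choose $g_O\in G$ with $g_Oj=i$. Applying $g_O$ shows that the symbol is a power of the symbol of $\pi_i$ at $g_O\mathfrak P'\cap k_i$, computed in $k_i$. The exponent depends only on the action of $g_O$ on $\mu_\ell$.

In $\mathcal O_{k_i,S}$, the element $\pi_i$ generates $\mathfrak P\cap k_i$, and $(\pi_{p',j})_i$ generates $g_O\mathfrak P'\cap k_i$. By the power reciprocity law in $k_i$, the last symbol is $((\pi_{p',j})_i/\mathfrak P)$ times a product of Hilbert symbols at places above $S$. Those Hilbert symbols depend only on the types.

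Thus the first factor contributes to $\gamma_{p'}$ the $e$-th power of a product of elements $(\pi_{p',j})_i\in k_i\subseteq K^\sigma$. The exponents in this product depend only on $i$ and $\mathbf t'$. Now (4) gives (8). ∎

Say that $\mathbf t$ is *linked* to $\mathbf t'$ if (8) is nonzero modulo $\ell$ for some $g$.

**Terms with a linked pair.** Write the large primes of $\mathfrak n$ as an ordered $n$-tuple, with weight $1/n!$. Fix a sequence of types in which the type at one position is linked to the type at another. Let $p,p'$ be the primes at these two positions, and fix all other data.

By Lemma 8, the sum over $p,p'$ has the form
$$\sum_{\substack{Np,\,Np'>y,\ p\ne p'\\ Np\,Np'\le Z}}a_pb_{p'}\,\psi_{\gamma_{p'}}(\mathfrak P\cap K^\sigma),\qquad|a_p|,|b_{p'}|\le1.\tag{9}$$
Here $Z$ is $X$ divided by the norm of the rest of $\mathfrak n$, and we may assume $Z\ge y^2$. The character $\psi_{\gamma_{p'}}$ of $K^\sigma$ ramifies above $p'$ and at no other prime outside $S$. So these characters are distinct, and Lemma 5 applies to them.

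Including the terms $p=p'$ costs $O(Z^{1/2})$. Put $W=y^{c/2}$, with $c$ as in Lemma 5. Divide the range of $Np'$ into $O(W\log X)$ intervals $(V/(1+W^{-1}),V]$. On each interval, replace the condition $Np\,Np'\le Z$ by $Np\le Z/V$.

The omitted pairs satisfy $Z/(1+W^{-1})<Np\,Np'\le Z$, so there are $O(Z/W)$ of them. By Lemma 5, each interval contributes $O(Zy^{-c}\log X)$. Hence (9) is $O(Zy^{-c/3})$.

Summing this over the small part of the pattern, the other large primes, the types and $n$ gives
$$\ll Xy^{-c/3}\sum_{N\mathfrak s\le X}\frac{(r\ell)^{\omega(\mathfrak s)}}{N\mathfrak s}\sum_{n\ge0}\frac{O(\log\log X)^n}{n!},$$
which is tiny.

**Terms with no linked pair.** We bound these by absolute values. In each term, choose for every $G$-orbit in $I$ one large prime whose label $i_p$ lies in that orbit. Let $\mathcal R$ be the set of chosen primes, so $|\mathcal R|\le r$.

Let $p\notin\mathcal R$ be a large prime of the term. Then (8) vanishes for every $p'\in\mathcal R$ and every $g$. Hence **the restriction $T_p|_I$ is determined by $(i_p,e_p)$ and the types of the primes in $\mathcal R$.**

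For $\sigma\in G$, let $\rho(\sigma)$ and $s_I(\sigma)$ be its numbers of fixed points and of orbits on $I$. Put $\iota(\sigma)=1$ if $J$ contains a $\sigma$-orbit of size prime to $\ell$, and $\iota(\sigma)=0$ otherwise. At most $\ell^{s(\sigma)-s_I(\sigma)-\iota(\sigma)}$ elements of $\mathcal H(\sigma,i)$ have a given restriction to $I$.

So the total weight in (7) of all choices $(i_p,e_p,T_p)$ at $p$ is at most $(\ell-1)w_I(\sigma_p)$, where
$$w_I(\sigma)=\rho(\sigma)\,\ell^{2-s_I(\sigma)-\iota(\sigma)}.$$

We claim that $w_I(\sigma)\le1$ for all $\sigma$, and that $w_I(1)<1$.

* Suppose $|I|\le2$. Then $|J|\le1$, which forces $r=3$, $|I|=2$, $|J|=1$ and $\ell\ge5$. So $\iota=1$, and $w_I(\sigma)$ is $0$ or $2/\ell$.
* Suppose $|I|\ge3$ and $\sigma$ acts nontrivially on $I$. Then $s_I\ge\rho+1$, so $w_I(\sigma)\le\rho\,\ell^{1-\rho}\le1$.
* Suppose $|I|\ge3$ and $\sigma$ acts trivially on $I$. Then $w_I(\sigma)\le|I|\ell^{2-|I|}$, which is at most 1 unless $\ell=2$ and $|I|=3$. In that case $|J|$ is odd, so $\iota=1$ and $w_I(\sigma)=3/4$.
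* Suppose $|I|\ge3$ and $\sigma=1$. If $J\ne\emptyset$, then $w_I(1)=|I|\ell^{1-|I|}<1$. If $J=\emptyset$, then $w_I(1)=r\ell^{2-r}<1$, because $C$ has genus at least 2.

This proves the claim. Also, $w_I$ is a class function that vanishes on elements with no fixed point in $\Omega$. So the mean of $(\ell-1)w_I$ over $G$ is $\kappa-\delta_0$ for some $\delta_0>0$.

For a given $\mathfrak n$, sum over $\mathcal R$, over the types of its primes, and over all remaining data. The result is
$$\ll\varepsilon^{-r}\prod_{\substack{p\mid\mathfrak n\\p\text{ small}}}r\ell\prod_{\substack{p\mid\mathfrak n\\p\text{ large}}}\big((\ell-1)w_I(\sigma_p)+\varepsilon\big).$$
By (A) and Chebotarev's theorem, the sum over $N\mathfrak n\le X$ is
$$\ll_\varepsilon X(\log X)^{\kappa-1-\delta_0+(r\ell+1)\varepsilon}.$$
For small $\varepsilon$, this gives the required bound in the first case.

### 5.3. Second case: $|I|\le2$, $|J|\ge2$, and some $i_p$ lies in $J$

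Let $j=i_p\in J$, choose $j'\in J\setminus\{j\}$, and put $\beta=D_j/D_{j'}$. By (4) and (5), the support of $\beta$ contains a prime above $p$. It lies above prime factors of $\mathfrak n$ whose labels are in $J$, and all such primes are small.

Let $\mathfrak Q$ be a prime of $L$ above a large prime factor of $\mathfrak n$. It divides $D_i$ for some $i\in I$. Hence
$$\beta\equiv\frac{\theta_i-\theta_j}{\theta_i-\theta_{j'}}\pmod{\mathfrak Q}.$$
The right side is an $S$-unit and an $\ell$-th power in $L$. So $\beta$ is an $\ell$-th power in $L_{\mathfrak Q}$. Lemma 6, with $\mathcal T=\mathcal E=\emptyset$, gives the required bound.

### 5.4. Third case: $|I|\le2$, $|J|\ge2$, and no $i_p$ lies in $J$

If $I=\emptyset$, then $\mathfrak n=(1)$, which leaves finitely many $\chi$. Assume $I\ne\emptyset$. By (5),
$$x-\theta_jz=u_jw_j^\ell\qquad(j\in J).\tag{10}$$

**Suppose $|J|\ge3$.** Fix $j_0\in J$. Let $Y'/K$ be the curve obtained by adjoining to $K(t)$ the $\ell$-th roots of the functions
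$$\frac{u_{j_0}(t-\theta_j)}{u_j(t-\theta_{j_0})},\qquad j\in J\setminus\{j_0\}.$$
By (10), $P$ lifts to $Y'(K)$. The curve $Y'$ is geometrically irreducible, of degree $\ell^{|J|-1}$ over $\mathbb P^1$. It has ramification index $\ell$ above $J$ and is unramified elsewhere. Thus
$$2\operatorname{genus}(Y')-2=\ell^{|J|-1}\big(|J|(1-1/\ell)-2\big)\ge0,$$
where we use that $|J|\ge4$ when $\ell=2$.

If the genus is at least 2, Faltings' theorem leaves finitely many $P$. If the genus is 1, apply Proposition 7 to the pullback of $f$. This function has order prime to $\ell$ at the points above $I$.

When $r\ge5$, the inequality $|I|\le2$ forces $|J|\ge3$. So **Theorem 1 is now proved for all covers with $r\ge5$.**

**Suppose $|J|=2$.** Then $r\le4$ and $\ell\ge3$. The factor of $A$ indexed by $J$ has the $k$-basis $1,(\theta_j)_{j\in J}$. So $w_j=x'-\theta_jz'$ for $j\in J$, with $x',z'\in k$.

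Equation (10) defines a $k$-morphism $\varphi:\mathbb P^1\to\mathbb P^1$ sending $[x':z']$ to $[x:z]$. In suitable coordinates over $K$, it is a constant times the $\ell$-th power map. It is totally ramified over $J$ and unramified elsewhere.

Let $C'$ be the normalized pullback of $C\to\mathbb P^1$ along $\varphi$. This is a geometrically connected $\mathbb Z/\ell$-cover with branch locus $\varphi^{-1}(I)$, and $\chi_P\in\operatorname{Sp}(C')$. It has $\ell|I|\ge5$ branch points, because $\ell=3$ forces $r=4$ and $|I|=2$. In particular its genus is at least 2.

The branch locus of $C'$ maps Galois-equivariantly to $\Omega$, so the invariant $\kappa$ of $C'$ is at most that of $C$. The case $r\ge5$, applied to $C'$, shows that these $\chi_P$ form a negligible set.

This completes the proof of Theorem 1. ∎

## 6. Proofs of the corollaries

**Proof of Corollary 2.** By Theorem 1, it suffices to construct $\gg X(\log X)^{\kappa-1}$ everywhere locally soluble twists with conductor norm at most $X$.

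Fix $\chi_0\in\operatorname{Sp}(C)$. Take $S$ suitable for $K$, with $\mathcal O_{k,S}$ principal. Include in $S$ the primes where $\chi_0$ ramifies, the primes of bad reduction of the cover, and all primes of norm at most $4g^2$.

Let $\chi'$ be locally trivial at the places in $S$ and ramified only at primes of $\mathcal P$. Then $C^{\chi_0+\chi'}$ has points over every completion:

* At $v\in S$, it is isomorphic to $C^{\chi_0}$.
* At $p\in\mathcal P\setminus S$, it has a trivial $k_p$-point.
* At the remaining primes it has good reduction, so the Weil bound and Hensel's lemma give a point.

Being smooth, it then also has nontrivial points over every completion.

By class field theory, these $\chi'$ correspond to the finitely supported families $(\chi_p:\mathbb F_p^\times\to\mathbb Z/\ell)_{p\in\mathcal P\setminus S}$ whose images sum to zero in the finite group $\operatorname{Hom}(\mathcal O_{k,S}^\times,\mathbb Z/\ell)$. The subgroup generated by the images of all the $\chi_p$ is already generated by those at a finite set $\mathcal R$ of primes. So every family supported outside $\mathcal R$ can be completed, by characters at $\mathcal R$, to one with sum zero.

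There are $\ell-1$ nonzero characters $\chi_p$ at each prime of $\mathcal P\setminus S$. The number of twists obtained is therefore at least $\sum(\ell-1)^{\omega(\mathfrak n)}$. The sum is over squarefree $\mathfrak n$ composed of primes in $\mathcal P\setminus(S\cup\mathcal R)$, with $N\mathfrak n\le cX$ for a fixed $c>0$. By Wirsing's mean value theorem [Ws], it is $\asymp X(\log X)^{\kappa-1}$. ∎

**Proof of Corollary 3.** A quadratic point $Q$, with conjugate $\bar Q$, gives a $k$-point $Q+\bar Q$ of $\operatorname{Sym}^2C$. We may assume that such a point exists, and use it to map $\operatorname{Sym}^2C$ onto a surface $W$ in the Jacobian. This map is an isomorphism away from at most one curve of genus 0.

By Faltings' theorem on subvarieties of abelian varieties [F2], the Zariski closure of $W(k)$ is a finite union of translates of abelian subvarieties. Since $W$ generates the Jacobian, our hypothesis excludes translates of dimension 2. So all but finitely many $k$-points of $\operatorname{Sym}^2C$ lie on finitely many geometrically irreducible curves $Z/k$ of geometric genus at most 1.

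Every curve in $C\times C$ dominates $C$, so it has geometric genus at least 2. Hence $Z$ is not the diagonal, and its preimage in $C\times C$ is geometrically irreducible. The normalization $\tilde Z$ of this preimage has genus at least 2, and exchanging the factors induces an involution on it.

With finitely many exceptions, $Q+\bar Q\in Z(k)$ implies that the character of $k(Q)/k$ lies in $\operatorname{Sp}(\tilde Z)$. By Theorem 1, only $O(X/(\log X)^\delta)$ of the $\asymp X$ quadratic extensions with discriminant norm at most $X$ arise in this way. ∎

**Proof of Corollary 4.** Such an extension is not constant, so it defines a geometrically connected cover of $\mathbb P^1$. By Theorem 1, its genus $(\ell-1)(r-2)/2$ is at most 1. Since $\ell\ge5$, this gives $r=2$. The two eigenvalues $\zeta_j$ are then inverse to each other and are permuted by $G_k$. So $\zeta_\ell+\zeta_\ell^{-1}\in k$.

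Conversely, under this condition there is even a one-parameter generic $\mathbb Z/\ell$-extension [DKLN, §2.3]. ∎
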